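# Ample Cones and Purity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wilson showed that the ample cone of a Calabi–Yau threefold can shrink under specialization only along hypersurfaces of the deformation space. We prove the corresponding statement in every dimension. It holds for all smooth projective families with nef anticanonical class, over any irreducible complex base, and more generally for log smooth families of pairs. We also show that an isomorphism between two families of Calabi–Yau manifolds, or of smooth minimal models, extends across codimension two in a smooth base. No polarization has to be preserved.

## 0. Introduction

Let $f\colon X\to S$ be a smooth projective family over an irreducible complex variety, and let $L$ be a line bundle on $X$ which is ample on one fiber. The set
$$N(L)=\{s\in S : L|_{X_s}\text{ is not ample}\}$$
is closed in $S$. For K3 surfaces it is empty or a divisor, because ampleness is destroyed by a $(-2)$-curve and such a curve survives in codimension one. Wilson [Wil] found the same picture for Calabi–Yau threefolds, where surfaces quasi-ruled over elliptic curves play the role of $(-2)$-curves.

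Wilson's proof uses the classification of the primitive contractions of a threefold, and no such classification is available in arbitrary dimension. As far as we know, it has been open whether the ample cone of a Calabi–Yau manifold of dimension at least four jumps only in codimension one. Our main result (the Purity Theorem) answers this question:

> *If the anticanonical class of every fiber is nef, then $N(L)$ is empty or has pure codimension one in $S$.*

The base may be singular, and the deformations of the fibers may be obstructed. The theorem also holds for log smooth families $(X,\Delta)\to S$ with $-(K+\Delta)$ nef on the fibers, in particular for log Calabi–Yau pairs.

The second problem we treat is the extension of isomorphisms. By Matsusaka and Mumford [MM], an isomorphism between the generic fibers of two smooth families of non-ruled varieties specializes if it respects polarizations. Without polarizations this fails in codimension one, already for K3 surfaces [BR]. We show that it cannot fail first in a higher codimension (the Extension Theorem):

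> *Let $X$ and $X'$ be smooth projective families over a smooth base. Suppose that the fibers of $X$ all have nef canonical class, or all have nef anticanonical class. Then every isomorphism $X\simeq X'$ defined outside a subset of codimension two in the base extends over the whole base.*

Both results follow from an inequality valid for arbitrary smooth projective families. If $X_s$ contains an unsplit rational curve $C$ with $L\cdot C\le 0$, then
$$\operatorname{codim}_s N(L)\le K_{X_s}\cdot C+1.$$
This bound is attained in every codimension, so the Purity Theorem needs some hypothesis on the canonical class. We do not know whether the Extension Theorem holds for arbitrary smooth fibers.

Several cases were known besides Wilson's. Paoletti [Pa] studied quasi-Fano threefolds. For holomorphic symplectic manifolds, purity follows from the deformation theory of rational curves due to Ran [Ra] and Amerik–Verbitsky [AV]. For surfaces with an anticanonical cycle see [GHK].

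The closest work in method is that of Wiśniewski [Wi1, Wi2], who proved that the ample cone is constant in smooth Fano families. The idea of comparing the Hard Lefschetz theorem on a special fiber with the dimension of a family of rational curves is his. We apply it to curves which are not $K$-negative, and take the dimension of the base into account. For a semiample class, our First Estimate also follows from the relation between Hard Lefschetz and semismall maps found by de Cataldo and Migliorini [CM].

Section 1 bounds the dimension of a correspondence which commutes with a Lefschetz operator. In Section 2 we state the main theorems and deduce them from two estimates, whose proofs occupy Sections 3 and 4. Appendix A lists the facts about rational curves that we use. Appendix B contains two examples.

**Notation.** All varieties are complex, and cohomology has rational coefficients.

- $S$ is an irreducible variety, and $s,t$ are closed points of $S$.
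- A *family* is a smooth projective morphism $f\colon X\to S$ with connected fibers $X_s$ of dimension $n$.
- $K$ is the relative canonical class, and $H$ is a relatively ample line bundle.
- Line bundles are written additively.
- A line bundle is *generically ample* if it is ample on at least one fiber.
- $\operatorname{codim}_sN$ is the least codimension in $S$ of an irreducible component of $N$ through $s$.
- $\overline{NE}(F)$ is the closed cone of curves of a projective variety $F$.
- A *rational curve* is an integral curve with normalization $\mathbb P^1$.

## 1. Some operators in cohomology

Let $g\colon P\to F$ be a morphism of connected smooth projective varieties. Poincaré duality defines a trace operator
$$g_!\colon H^i(P)\to H^{i+2\dim F-2\dim P}(F)$$
by the rule
$$\int_F g_!(\alpha)\,\beta=\int_P\alpha\, g^*(\beta).\tag{1.1}$$
It satisfies the projection formula $g_!(\alpha\, g^*\beta)=g_!(\alpha)\,\beta$.

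**Definition 1.1.** Let $\dim F=n$. A class $\mu\in H^2(F)$ is a *Lefschetz class* if $\mu^j\colon H^{n-j}(F)\to H^{n+j}(F)$ is an isomorphism for all $j\ge0$.

For such a class, the $\mathbb Q[\mu]$-module $H^*(F)$ is generated by the primitive elements. These are the elements $\alpha\in H^{n-j}(F)$, $j\geq 0$, with $\mu^{j+1}\alpha=0$.

**Lemma 1.2.** *An endomorphism $\Gamma$ of $H^*(F)$ of negative degree which commutes with a Lefschetz class $\mu$ is zero.*

*Proof.* Let $\Gamma$ have degree $-\delta\le-1$, and let $\alpha\in H^{n-j}(F)$ be primitive. Then $\Gamma\alpha\in H^{n-j-\delta}(F)$, and
$$\mu^{j+\delta}\,\Gamma\alpha=\Gamma(\mu^{j+\delta}\alpha)=0.$$
Since $\mu^{j+\delta}$ is injective on $H^{n-j-\delta}(F)$, we get $\Gamma\alpha=0$. Thus the $\mathbb Q[\mu]$-linear map $\Gamma$ vanishes on a set of generators. ∎

**Lemma 1.3.** *Let $P$ be a connected smooth projective variety, and let $(e_1,e_2)\colon P\to F\times F$ be generically finite onto its image. If $e_1^*\mu=e_2^*\mu$ for a Lefschetz class $\mu$, then $\dim P\le n$.*

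*Proof.* Put $p=\dim P$ and $\Gamma=e_{2!}\,e_1^*$. This operator has degree $2(n-p)$. By the projection formula,
$$\Gamma(\mu\alpha)=e_{2!}(e_2^*\mu\cdot e_1^*\alpha)=\mu\,\Gamma(\alpha).$$

Let $\eta$ be an ample class on $F$. Generic finiteness gives $\int_P(e_1^*\eta+e_2^*\eta)^p>0$. By (1.1), for some $i$ we therefore have
$$\int_F\Gamma(\eta^i)\,\eta^{p-i}=\int_Pe_1^*\eta^i\cdot e_2^*\eta^{p-i}\neq0.$$
So $\Gamma\ne0$, and Lemma 1.2 gives $p\le n$. ∎

Unlike ampleness, the Lefschetz property is not lost under specialization.

**Lemma 1.4.** *If $M$ is a generically ample line bundle on a family $X\to S$, then $c_1(M)$ is a Lefschetz class on every fiber.*

*Proof.* The sheaves $R^if_*\mathbb Q$ are local systems on the connected space $S(\mathbb C)$. The morphism
$$c_1(M)^j\colon R^{n-j}f_*\mathbb Q\to R^{n+j}f_*\mathbb Q$$
is an isomorphism at one point by the Hard Lefschetz theorem. Hence it is an isomorphism everywhere. ∎

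## 2. Purity Theorem

**Definition 2.1.** A *log smooth family* is a family $X\to S$ together with a $\mathbb Q$-divisor $\Delta=\sum a_iD_i$, $0\le a_i\le1$. Here the $D_i$ are effective Cartier divisors. For each $k\ge1$, the scheme-theoretic intersection of any $k$ of them must be empty or smooth over $S$ of relative dimension $n-k$. The case $\Delta=0$ is allowed.

**Theorem 2.2 (Purity).** *Let $(X,\Delta)\to S$ be a log smooth family such that $-(K+\Delta)$ is nef on every fiber. If $L$ is generically ample, then every irreducible component of $N(L)$ has codimension one in $S$.*

Nefness is not an open condition in general, but the theorem describes where it fails.

**Corollary 2.3.** *In a family as in Theorem 2.2, let $L$ be nef on one fiber. Then the set of $s$ for which $L|_{X_s}$ is not nef is a union of at most countably many subvarieties of codimension one.*

*Proof.* This set equals $\bigcup_{j\ge1}N(jL+H)$, and each $jL+H$ is generically ample. ∎

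**Theorem 2.4 (Extension).** *Let $S$ be smooth, and let $U\subset S$ be an open subset whose complement has codimension at least two. Let $X$ and $X'$ be families over $S$. Suppose that either*

**a)** *$(X,\Delta)\to S$ satisfies the hypothesis of Theorem 2.2 for some $\Delta$; or*

**b)** *some fiber of $X$ has nef canonical class.*

*Then every $U$-isomorphism $\varphi\colon X_U\to X'_U$ extends to an $S$-isomorphism $X\to X'$.*

The proofs rest on two estimates for rational curves.

**Definition 2.5.** A rational curve on a smooth projective variety is *unsplit* if it is not numerically equivalent to a sum of two or more rational curves, repetitions being allowed.

**Theorem 2.6 (The First Estimate).** *Let $F$ be a connected smooth projective variety of dimension $n$. Let $g\colon\mathbb P^1\to F$ be the normalization of an unsplit rational curve $C$. If $\mu\cdot C=0$ for some Lefschetz class $\mu$, then*
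$$\dim_{[g]}\operatorname{Hom}(\mathbb P^1,F)\le n+1.$$

**Theorem 2.7 (The Second Estimate).** *Let $L$ be a generically ample line bundle on a family $X\to S$. If $C\subset X_s$ is an unsplit rational curve with $L\cdot C\le0$, then*
$$1\le\operatorname{codim}_sN(L)\le K\cdot C+1.$$

We first draw two consequences of the Second Estimate.

**Corollary 2.8.** *Let $(X,\Delta)\to S$ be a log smooth family, and let $L$ be generically ample. Suppose that an extremal ray $R$ of $\overline{NE}(X_s)$ satisfies*
$$L\cdot R\le0\qquad\text{and}\qquad(K+\Delta)\cdot R\le0.$$
*Then $(K+\Delta)\cdot R=0$ and $\operatorname{codim}_sN(L)=1$.*

*Proof.* We use induction on $n$. For $n=0$ there are no rays.

Suppose first that $D_i\cdot R\ge0$ for all $i$. Then
$$K\cdot R\le(K+\Delta)\cdot R\le0.$$
The bundle $L|_{X_s}$ is big. Indeed, for $m\gg0$ the higher cohomology of $mL$ vanishes on the generic fiber. By semicontinuity, $h^0(X_s,mL)\ge\chi(X_s,mL)$, and the right side is a polynomial of degree $n$ with positive leading coefficient.

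By Lemma A.5, the ray $R$ is spanned by an unsplit rational curve $C$. Theorem 2.7 gives
$$1\le\operatorname{codim}_sN(L)\le K\cdot C+1\le1,$$
and both assertions follow.

Suppose now that $D_i\cdot R<0$ for some $i$. Then $G\cdot R<0$ for a connected component $G$ of $D_i\cap X_s$. By Lemma A.6, an extremal ray $R'$ of $\overline{NE}(G)$ maps onto $R$.

Since $D_i$ is smooth and projective over $S$, in its Stein factorization $D_i\to\tilde S\to S$ the second map is finite étale. Let $s'\in\tilde S$ correspond to $G$, and let $S'$ be an irreducible component of $\tilde S$ through $s'$. The map $S'\to S$ is finite and surjective. Put
$$Y=D_i\times_{\tilde S}S',\qquad \Delta_Y=\sum_{j\ne i}a_jD_j|_Y.$$
Then $(Y,\Delta_Y)\to S'$ is a log smooth family of relative dimension $n-1$ with $Y_{s'}=G$, and $L|_Y$ is generically ample.

Let $z'$ generate $R'$, and let $z\in R$ be its image. By adjunction,
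$$(K_G+\Delta_Y)\cdot z'=(K+\Delta)\cdot z+(1-a_i)\,D_i\cdot z\le(K+\Delta)\cdot z\le0.$$
The induction hypothesis applies to $R'$. It shows that the left side vanishes, so $(K+\Delta)\cdot z=0$. It also gives a subvariety of codimension one in $S'$ which passes through $s'$ and lies in $N(L|_Y)$. The image of this subvariety in $S$ has codimension one, passes through $s$, and lies in $N(L)$. ∎

Part a) of the next corollary is known; see [Wi1]. In part b) we add a large multiple of $K$ in order to isolate the $K$-trivial rays. A similar device occurs in [Ka].

**Corollary 2.9.** *Let $X\to S$ be a family in which one fiber has nef canonical class.*

**a)** *$K$ is nef on every fiber.*

**b)** *If $L$ is generically ample, then for $j\gg0$ every irreducible component of $N(L+jK)$ has codimension one.*

*Proof.* a) Otherwise, by Property A.4, some $\overline{NE}(X_s)$ has an extremal ray $R$ with $K\cdot R<0$. For $j\gg0$ the bundle $H+jK$ is generically ample and negative on $R$. Corollary 2.8 then gives $K\cdot R=0$, a contradiction.

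b) By a), the closed sets $N(L+jK)$ decrease as $j$ grows. They are therefore equal to a fixed set $N$ for all $j\ge j_0$. Let $s\in N$. By Property A.4, for each $j\ge j_0$ there is an extremal ray $R_j$ of $\overline{NE}(X_s)$ with $(L+jK)\cdot R_j\le0$.

As above, $L|_{X_s}$ is big. Write $L|_{X_s}\sim_{\mathbb Q}A+E$ with $A$ ample and $E$ effective. Choose a rational $\varepsilon>0$ such that $(X_s,\varepsilon E)$ is klt. Since $K$ is nef, for $j\ge\max(j_0,1/\varepsilon)$ we have
$$\Bigl(K+\varepsilon E+\frac\varepsilon2A\Bigr)\cdot R_j<(K+\varepsilon L)\cdot R_j\le\varepsilon\,(L+jK)\cdot R_j\le0.$$
By the Cone Theorem, only finitely many extremal rays are negative for the class on the left. Hence one ray $R$ equals $R_j$ for infinitely many $j$. This forces $K\cdot R=0$ and $L\cdot R\le0$.

Corollary 2.8, applied to $L+j_0K$, gives $\operatorname{codim}_sN=1$. Taking for $s$ a point which lies on only one component of $N$, we see that this component has codimension one. ∎

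We can now prove the main results.

*Proof of Theorem 2.2.* Let $s$ lie on exactly one irreducible component of $N(L)$. By Property A.4 there is an extremal ray $R$ of $\overline{NE}(X_s)$ with $L\cdot R\le0$. By hypothesis $(K+\Delta)\cdot R\le0$. Corollary 2.8 shows that the component has codimension one. ∎

*Proof of Theorem 2.4.* Let $H'$ be relatively ample for $f'\colon X'\to S$. Since $X$ is smooth, $\varphi^*H'$ extends to a line bundle $L$ on $X$. This bundle is generically ample, and $N(L)\subset S\setminus U$.

In case a), Theorem 2.2 shows that $N(L)$ is empty.

In case b), Corollary 2.9 a) shows that the canonical class is nef on all fibers of $X$. It is then nef on the fibers of $X'$ over $U$, and so on all fibers of $X'$. Replace $H'$ by $H'+jK_{X'/S}$ and $L$ by $L+jK_{X/S}$. The first bundle is still relatively ample, and $\varphi$ still identifies the two bundles over $U$. For $j\gg0$, Corollary 2.9 b) shows that the new set $N(L)$ is empty.

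In both cases we may thus assume that $L$ is relatively ample. Let $\iota\colon U\to S$ be the inclusion. The complements of $X_U$ and $X'_U$ have codimension at least two in the smooth varieties $X$ and $X'$. Therefore
$$\bigoplus_{m\ge0} f_*(mL)=\bigoplus_{m\ge0}\iota_*\bigl(f_*(mL)|_U\bigr)\simeq\bigoplus_{m\ge0}\iota_*\bigl(f'_*(mH')|_U\bigr)=\bigoplus_{m\ge0} f'_*(mH')$$
as graded $\mathcal O_S$-algebras. Taking $\operatorname{Proj}$ gives an isomorphism $X\to X'$ which restricts to $\varphi$. ∎

It remains to establish Theorems 2.6 and 2.7.

## 3. Proof of The First Estimate

Let $V$ be an irreducible component of $\operatorname{Hom}(\mathbb P^1,F)$ through $[g]$, and write $\dim V=d+3$. We must show that $d\le n-2$. We do so by applying Lemma 1.3 to the variety of pairs of points lying on a common curve of the family.

Property A.2 provides an irreducible projective variety $T_0$ of dimension $d$, a $\mathbb P^1$-bundle $\mathcal C_0\to T_0$, and an evaluation map $\mathcal C_0\to F$. Choose a projective resolution $T\to T_0$. Let $\pi\colon\mathcal C\to T$ be the induced bundle, and let $e\colon\mathcal C\to F$ be its evaluation map. Put
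$$P=\mathcal C\times_T\mathcal C.$$
This is a connected smooth projective variety of dimension $d+2$. It has two evaluation maps $e_1,e_2\colon P\to F$.

**Lemma 3.1.** *The map $(e_1,e_2)\colon P\to F\times F$ is generically finite onto its image.*

*Proof.* The variety $P$ is birational to $P_0=\mathcal C_0\times_{T_0}\mathcal C_0$, so we may work with $P_0$. Let $x\ne y$ be points of $F$. By Property A.3, only finitely many points of $T_0$ correspond to curves through both $x$ and $y$. The evaluation map is finite on each fiber of $\mathcal C_0$. Hence the fiber of $P_0\to F\times F$ over $(x,y)$ is finite. The image of $P_0$ is not contained in the diagonal, and the lemma follows. ∎

**Lemma 3.2.** *One has $e_1^*\mu=e_2^*\mu$ in $H^2(P)$.*

*Proof.* Let $\eta$ be an ample class on $F$. Its pull-back has positive degree on the fibers of $\pi$, so the Leray–Hirsch theorem gives
$$H^2(\mathcal C)=\pi^*H^2(T)\oplus\mathbb Q\cdot e^*\eta.$$
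The class $e^*\mu$ has degree $\mu\cdot C=0$ on the fibers. Thus $e^*\mu=\pi^*\nu$ for some $\nu\in H^2(T)$. Both $e_1^*\mu$ and $e_2^*\mu$ equal the pull-back of $\nu$ to $P$. ∎

Lemma 1.3 now gives $d+2\le n$. Hence $\dim V\le n+1$, which proves Theorem 2.6. ∎

## 4. Proof of The Second Estimate

Let $g\colon\mathbb P^1\to X_s$ be the normalization of $C$. Choose an irreducible component $\mathcal V$ of $\operatorname{Hom}_S(\mathbb P^1_S,X)$ through $[g]$, with its reduced structure. Let $W\subset S$ be the closure of its image. Then $W$ is irreducible and contains $s$.

**Lemma 4.1.** *The variety $W$ is contained in $N(L)$.*

*Proof.* The degree of the pull-back of a line bundle on $X$ is constant along $\mathcal V$. Every map $g'\colon\mathbb P^1\to X_t$ belonging to $\mathcal V$ therefore satisfies $\deg g'^*H>0$ and $\deg g'^*L\le0$. So $g'$ is non-constant, and $L$ is not ample on $X_t$. Since $N(L)$ is closed, it contains $W$. ∎

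**Lemma 4.2.** *The fiber $\mathcal V_s$ has dimension at most $n+1$ at $[g]$.*

*Proof.* Consider the line bundle
$$M=(H\cdot C)\,L-(L\cdot C)\,H.$$
It satisfies $M\cdot C=0$. Since $H\cdot C>0$ and $L\cdot C\le0$, it is ample on every fiber on which $L$ is ample. By Lemma 1.4, $c_1(M)$ is a Lefschetz class on $X_s$. Since $\mathcal V_s$ is a subscheme of $\operatorname{Hom}(\mathbb P^1,X_s)$, the assertion follows from Theorem 2.6. ∎

Combining Property A.1, the theorem on the dimension of fibers, and Lemma 4.2, we obtain
$$n-K\cdot C+\dim S\le\dim\mathcal V\le\dim W+\dim_{[g]}\mathcal V_s\le\dim W+n+1.\tag{4.1}$$
Thus $W$ has codimension at most $K\cdot C+1$ in $S$. By Lemma 4.1,
$$\operatorname{codim}_sN(L)\le K\cdot C+1.$$
The lower bound holds because $N(L)\ne S$. This proves Theorem 2.7. ∎

**Remark 4.3.** If $K\cdot C=0$, all the inequalities in (4.1) are equalities. The curve $C$ then moves in $X_s$ in a family of dimension exactly $n-2$, one more than expected. For $n=3$ it sweeps out a surface, in agreement with [Wil].

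## Appendix A. Some properties of rational curves

Here we state the standard results used above and deduce two lemmas from them. The letter $F$ denotes a connected smooth projective variety.

**Property A.1 (Deformations of maps; [Ko, II.1.7]).** *Let $X\to S$ be a family of relative dimension $n$, and let $g\colon\mathbb P^1\to X_s$ be a morphism. Every irreducible component of $\operatorname{Hom}_S(\mathbb P^1_S,X)$ through $[g]$ has dimension at least $n-\deg g^*K+\dim S$.*

**Property A.2 (Unsplit families; [Ko, II.2]).** *Let $V$ be an irreducible component of $\operatorname{Hom}(\mathbb P^1,F)$ containing the normalization of an unsplit rational curve. The images of the maps in $V$ form a closed irreducible subset of the Chow variety, of dimension $\dim V-3$. The normalization $T_0$ of this subset carries a $\mathbb P^1$-bundle $\mathcal C_0\to T_0$ with a morphism $\mathcal C_0\to F$. On each fiber, this morphism is the normalization of the corresponding curve.*

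Definition 2.5 enters here twice. It makes every map in $V$ birational onto its image. It also makes the subset closed, because a limit of rational curves is a sum of rational curves.

**Property A.3 (Mori's Bend and Break; [Ko, II.5]).** *In the situation of Property A.2, only finitely many curves of the family pass through two given distinct points of $F$.*

**Property A.4 (The cone of curves; [KM, Theorems 1.18 and 3.7]).**

**a)** *(Kleiman's criterion.) A line bundle is ample if and only if it is positive on $\overline{NE}(F)\setminus\{0\}$.*

**b)** *(Cone Theorem.) Let $B$ be an effective $\mathbb Q$-divisor such that $(F,B)$ is klt. Every $(K_F+B)$-negative extremal ray is spanned by a rational curve. For an ample $\mathbb Q$-divisor $A$, only finitely many extremal rays are $(K_F+B+A)$-negative.*

By a), the cone $\overline{NE}(F)$ has a compact base. A linear function on this base attains its minimum at an extreme point. So a line bundle which is not ample is non-positive on some extremal ray, and one which is not nef is negative on some extremal ray.

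**Lemma A.5.** *Let $L$ be a big line bundle on $F$. An extremal ray $R$ with $L\cdot R\le0$ and $K_F\cdot R\le0$ is spanned by an unsplit rational curve.*

*Proof.* Write $L\sim_{\mathbb Q}A+E$ with $A$ ample and $E$ effective. Then $E\cdot R<0$. For a small rational $\varepsilon>0$, the pair $(F,\varepsilon E)$ is klt and $(K_F+\varepsilon E)\cdot R<0$. By the Cone Theorem, $R$ contains the class of a rational curve.

Choose such a curve $C$ of minimal degree with respect to an ample line bundle. Suppose that $C$ is numerically equivalent to a sum of two or more rational curves. Since $R$ is extremal, their classes all lie in $R$. Their degrees are smaller than that of $C$, a contradiction. ∎

**Lemma A.6.** *Let $G\subset F$ be a smooth connected divisor, and let $R$ be an extremal ray with $G\cdot R<0$. Then $R$ is the image of an extremal ray of $\overline{NE}(G)$.*

*Proof.* Let $\Sigma$ be the image of $\overline{NE}(G)$ in $\overline{NE}(F)$. An ample class on $F$ restricts to an ample class on $G$. Hence no non-zero element of $\overline{NE}(G)$ maps to zero, and $\Sigma$ is closed.

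A curve not contained in $G$ has non-negative intersection with $G$. A sum of two closed subcones of a cone with compact base is closed. Therefore
$$\overline{NE}(F)=\Sigma+\{z\in\overline{NE}(F):G\cdot z\ge0\}.$$
Since $R$ is extremal and $G\cdot R<0$, we get $R\subset\Sigma$. The preimage of $R$ is a non-zero closed face of $\overline{NE}(G)$. Any extremal ray of this face has the required property. ∎

## Appendix B. Two examples

**Example B.1 (The Second Estimate is sharp).** Fix $c\ge1$ and put
$$S=\operatorname{Ext}^1_{\mathbb P^1}(\mathcal O(c+1),\mathcal O)\simeq\mathbb A^c.$$
Let $\mathcal E$ be the universal extension on $\mathbb P^1\times S$. Let $X$ be its bundle of one-dimensional quotients, and let $L=\mathcal O_X(1)$.

Each $\mathcal E_t$ is globally generated, so it is ample unless it has a quotient $\mathcal O$. There are no non-zero maps $\mathcal O(c+1)\to\mathcal O$, so such a quotient splits the extension. Hence $N(L)=\{0\}$, which has codimension $c$.

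The fiber $X_0$ is the Hirzebruch surface $\mathbb F_{c+1}$. Its negative section $C$ is unsplit, with $L\cdot C=0$ and $K\cdot C=c-1$. So equality holds in the upper bound of Theorem 2.7.

The surface $X_0$ is toric, and thus carries a boundary $\Delta$ with $K+\Delta=0$. This shows that the boundary in Theorem 2.2 must be given on the family, and not only on the special fiber.

**Example B.2 (Flatness is not enough).** The threefold
$$\{xy=s_1s_2z^2\}\subset\mathbb P^2\times\mathbb A^2$$
has a single singular point, a node over the origin. Blowing up $\{x=s_1=0\}$ or $\{x=s_2=0\}$ gives its two small resolutions. Both are smooth varieties, flat and projective over $\mathbb A^2$, with relatively nef anticanonical class. They are identified over $\mathbb A^2\setminus\{0\}$. This identification is the Atiyah flop, which does not extend to an isomorphism. So Theorem 2.4 requires the morphisms to be smooth.
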